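\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\cc}{\mathfrak c}
\newcommand{\bb}{\mathtt b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diam}{diam}
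\DeclareMathOperator{\supp}{supp}

\title{The lower bound in the Arnold--Kozlov--Neishtadt conjecture\\ for smooth nearly--integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\small\tableofcontents}

\begin{abstract}
\noindent
\begin{itemize}
\item[(i)] Arnold, Kozlov and Neishtadt conjectured that, in a generic nearly--integrable system with $n\ge3$ degrees of freedom, the points lying on no invariant torus fill a set of measure of order $\e$. The work of Biasco and Chierchia concerns the upper bound. We prove the lower bound, in finite smoothness.

\smallskip
{\bf Theorem} {\sl Let $h$ be smooth and strictly convex, $n\ge3$ and $r\ge r_0(n)$. For a prevalent $f\in C^r$ there are $c,\e_0>0$ such that, for every $0<\e<\e_0$, the flow of
$$H_\e=h(y)+\e f(y,x),\qquad (y,x)\in\R^n\times\T^n,$$
has a positive Lyapunov exponent on a set of measure at least $c\e$. In particular the non--torus set has measure at least $c\e$.}

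\item[(ii)] For a prevalent potential $f=f(x)$, a set of measure at least $c\e$ consists of orbits which either have a positive exponent or drift in action by a quantity of order one.

\item[(iii)] The main tool is the Structure Theorem of \S\ref{sec:str}, proved in \S\S\ref{sec:ret}--\ref{sec:proof}. For a typical Hamiltonian, and outside a very small set of orbits, the logarithm of the norm of the linearized flow is additive in time up to an error $t^{1-\vt}\log t$. This holds wherever the orbit travels, so no control of Arnold diffusion is needed.

\item[(iv)] Near a suitable double resonance, averaging gives exponential growth for a finite time on a set of measure of order $\e$. The Structure Theorem shows that this growth is not undone later.
\end{itemize}
\end{abstract}

\section{Functional setting and Main Theorem}

Let $n\ge3$ and $\T^n=\R^n/2\pi\Z^n$. Let $h\in C^\infty(\R^n)$ have positive definite Hessian and tend to $+\infty$ at infinity, and put $\omega:=h'$. Fix a shell $S:=\{E_1\le h\le E_2\}$, with $\min h<E_1<E_2$, and a closed ball $\mathcal B$ containing $S$ in its interior. We study $H_\e=h+\e f$, with $f$ in one of the Banach spaces
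$$\cA^r:=C^r(\mathcal B\times\T^n),\qquad \cA^r_{\rm pot}:=C^r(\T^n),\qquad r\in\mathbb N .$$
For small $\e$ the orbits starting in $S\times\T^n$ exist for all times, by conservation of energy.

Along an orbit $z(t)=(y(t),x(t))=\phi^t(z)$ of a Hamiltonian flow we set
\begin{equation}\label{L}
L(s,t):=\log\|D\phi^{t-s}(z(s))\|,\qquad \Delta(a,t,b):=L(a,t)+L(t,b)-L(a,b).
\end{equation}
A symplectic matrix and its inverse have the same norm, so $L$ is symmetric and $L,\Delta\ge0$. The top Lyapunov exponent is $\chi(z):=\limsup_{t\to+\infty}L(0,t)/t$. We call a Hamiltonian {\sl chaotic} if $\chi>0$ on a set of positive Liouville measure. For $H_\e$, Gronwall's inequality in the norm $(|\delta x|^2+|\delta y|^2/\e)^{1/2}$ gives
\begin{equation}\label{gron}
L(s,t)\le\tfrac12|\log\e|+C\sqrt\e\,|t-s|,\qquad \chi\le C\sqrt\e .
\end{equation}

By an {\sl invariant torus} we mean an invariant $C^1$ Lagrangian torus, of any homotopy type, on which the flow is $C^1$--conjugate to a linear flow. The {\sl non--torus set} is the complement of their union in $S\times\T^n$. On an invariant torus $D\phi^t$ is bounded on the tangent bundle and, by duality, on the normal bundle, so it grows at most linearly. Thus {\sl the non--torus set contains $\{\chi>0\}$}.

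A {\sl primitive pair} is a pair $k_1,k_2\in\Z^n$ which can be completed to a basis of $\Z^n$. It defines the double resonance $\cR:=\{k_1\cdot\omega=k_2\cdot\omega=0\}$, a submanifold of codimension two. For $y\in\cR$ the {\sl secular Hamiltonian} on $\R^2\times\T^2$ is
\begin{equation}\label{sec}
\mathsf H_y(\xi,\varphi):=\frac12\sum_{i,j=1}^2\big(h''(y)k_i\cdot k_j\big)\xi_i\xi_j+\sum_{j\in\Z^2}f_{j_1k_1+j_2k_2}(y)\,e^{{\rm i}j\cdot\varphi},
\end{equation}
where the $f_k$ are the Fourier coefficients of $f$.

Fix an interior point $y_0$ of $S$ at which $\omega$ is parallel to the third coordinate vector $e_3$. A radius $\rho_0=\rho_0(h,S)>0$, with $B(y_0,4\rho_0)\subset S$, and an exponent $\vt=\vt(n,r)\in(0,1)$ will be fixed in \S\ref{sec:str}. Let $O$ be the interior of $S$ in the case of $\cA^r$, and the open ball $B(y_0,4\rho_0)$ in the case of $\cA^r_{\rm pot}$.

\begin{definition}{\bf (The class $\cP_r$)}
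In either space, $\cP_r$ is the set of functions $f$ with the following two properties.

\smallskip\noindent
(P1) For some primitive pair, the points $y\in\cR\cap B(y_0,\rho_0)$ at which $\mathsf H_y$ is chaotic form a set of positive $(n-2)$--dimensional measure.

\smallskip\noindent
(P2) There are $C,\e_0>0$ such that, if $0<\e<\e_0$ and $p\ge1/\e$ is a power of two, then
\begin{equation}\label{P2}
\Delta(a,t,b)\le C\log p\,\Big(1+\frac{\sqrt\e\,(b-a)}{|\log\e|}\Big)^{1-\vt}\qquad\text{for all }0\le a\le t\le b\le p
\end{equation}
at all points whose orbit stays in $O\times\T^n$ during $[0,p]$, except for a set of measure at most $p^{-10}$.
\end{definition}

A Borel subset $\cP$ of a Banach space is {\sl prevalent} if there is a random element $g$ with compact range such that, for every $f_0$, almost surely $f_0+g\in\cP$. Prevalent sets are dense, and countable intersections of prevalent sets are prevalent \cite{HSY}. The next proposition is deduced from the Structure Theorem in Appendix~\ref{app:class}. Throughout, $r_0(n)$ is a large integer depending only on $n$.

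\begin{proposition}\label{prev}
For $r\ge r_0(n)$ the class $\cP_r$ is prevalent, both in $\cA^r$ and in $\cA^r_{\rm pot}$.
\end{proposition}

\begin{theorem}\label{main}
Let $r\ge r_0(n)$ and $f\in\cP_r\subset\cA^r$. There are $c,\e_0>0$ such that, for every $0<\e<\e_0$,
$$\int_{S\times\T^n}\chi\ \ge\ c\,\e^{3/2},\qquad \meas\{z\in S\times\T^n:\ \chi(z)>0\}\ \ge\ c\,\e .$$
In particular the non--torus set of $H_\e$ has measure at least $c\e$.
\end{theorem}

\begin{theorem}\label{mainpot}
Let $r\ge r_0(n)$ and $f\in\cP_r\subset\cA^r_{\rm pot}$. There are $c,\e_0>0$ such that, for every $0<\e<\e_0$,
$$\meas\big\{z\in S\times\T^n:\ \chi(z)>0\ \text{ or }\ \sup\nolimits_{t\in\R}|y(t)-y(0)|\ge\rho_0\big\}\ \ge\ c\,\e .$$
In particular the invariant tori on which the actions oscillate by less than $\rho_0$ leave out a set of measure at least $c\e$.
\end{theorem}

\begin{remark}
(i) The conjecture is stated in \cite[p.~285]{AKN}. Classical KAM theory bounds the non--torus set by $O(\sqrt\e)$, also in class $C^r$ \cite{Po}. For $h=|y|^2/2$ and generic analytic potentials, Biasco and Chierchia \cite{BC1,BC2} lowered this to $\e|\log\e|^a$; an extension to convex $h$ is outlined in \cite{BBCZ}. The heuristic argument of \cite{AKN} for the lower bound takes for granted that \eqref{sec} has a non--torus set of positive measure, and that this set survives the coupling with the other degrees of freedom. As far as we know, it had not been proved that the non--torus set of a typical nearly--integrable system has positive measure at all.

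(ii) By Pesin's formula and \cite{Po}, Theorem~\ref{main} shows that positive metric entropy and a positive measure set of KAM tori coexist in typical nearly--integrable systems. Positive metric entropy near integrable systems was known for specially designed perturbations \cite{Ch,BT,BCI}. For the standard map, which is far from integrable at large parameters, positive exponents were obtained in \cite{BXY} with noise renewed at every step, and recently without noise \cite{OAI,Sl}. None of these results is used here. Our systems are autonomous and deterministic: randomness enters only in the choice of $f$.

(iii) We do not prove the conjecture in the analytic class: the proof uses perturbations with small support, and a prevalent subset of $C^r$ need not contain analytic functions. Nor do we prove the matching upper bound in $C^r$. The alternative in Theorem~\ref{mainpot} appears because a potential cannot distinguish an orbit from its time reversal.

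(iv) Several ingredients are borrowed. Lemma~\ref{yom} is Yomdin's \cite{Y}. The last step of Lemma~\ref{logt} is the avalanche principle of Goldstein and Schlag \cite{GS}, who also compare growth rates at successive time scales; to our knowledge, tracking the loss of growth across scales is also the point of view of \cite{OAI}. Close returns are the classical obstacle to perturbing along an orbit, see Kaloshin and Hunt \cite{KH}. Coding a repetitive orbit by pointers is an idea from data compression, see \cite{OW}.
\end{remark}

\section{Normal forms at double resonances}

In this section we extract from (P1) a finite--time statement on $H_\e$. We need the fact that positive exponents survive a conservative perturbation of size $\sigma$ for an {\sl arbitrarily large} multiple of the time $|\log\sigma|$. The proof is in Appendix~\ref{app:misc}.

\begin{lemma}\label{logt}
Let $F_0$ be a volume preserving $C^2$ diffeomorphism of $\R^i\times\T^j$, and $\cK$ a compact invariant set. Assume that almost every point of $\cK$ has at most one positive Lyapunov exponent, counted with multiplicity, and that a subset of positive measure has one. Then there is $c_1>0$ with the following property. Let $A\ge1$, $\sigma<\sigma_A$, and $k=\lceil A|\log\sigma|\rceil$. Let $F_1,F_2,\dots$ be injective volume preserving maps, $\sigma$--close to $F_0$ in $C^1$ on the $1$--neighborhood of $\cK$. Then, on a subset of $\cK$ of measure at least $c_1$, the composition $F_k\circ\dots\circ F_1$ is defined and its derivative has norm at least $e^{c_1k}$.
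\end{lemma}

\begin{proposition}\label{finite}
Let $f$ satisfy {\rm(P1)} and let $r$ be large. There are $c_2,C>0$ such that, for every large $A$ and $\e<\e(A)$, there are sets $U\subset U'\subset B(y_0,2\rho_0)\times\T^n$ with
\begin{gather}
\meas U'\le C\e,\qquad \phi^t(U)\subset U'\quad\text{for }|t|\le\e^{-r/(20n)},\label{conf}\\
\int_U L(0,t_1)\ge c_2\,\e^{3/2}\,t_1,\qquad\text{where } t_1:=\lceil A|\log\e|\rceil/\sqrt\e .\label{grow}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Lambda=\Z k_1+\Z k_2$ and $\mu=\sqrt\e$. The map $\omega$ sends $\cR$ diffeomorphically onto an open subset of $\Lambda^\perp$. So we can fix $\gamma$, $E$ and a set $\cR_*\subset\cR\cap B(y_0,\rho_0)$ of positive measure such that, for $y_*\in\cR_*$,
$$|k\cdot\omega(y_*)|\ge\gamma|k|^{-n-1}\qquad\forall\,k\in\Z^n\setminus\Lambda,$$
and $\mathsf H_{y_*}$ is chaotic on $\{\mathsf H_{y_*}\le E\}$.

{\sl Normal form.} Put $y=y_*+\mu Y$ and $\omega_*=\omega(y_*)$. The flow is generated by $\omega_*\cdot Y+\mu R_1$, where $R_1=\frac12h''(y_*)Y\cdot Y+f(y_*,x)+O(\mu)$ in $C^{r-1}$ on bounded sets. Let $[\,\cdot\,]$ be the projection on the Fourier modes in $\Lambda$. Given a Hamiltonian $\omega_*\cdot Y+\mu Z+\mu^iR_i$ with $Z=[Z]$, solve $\omega_*\cdot\partial_xG=R_i-[R_i]$ and compose with the time--one map of $\mu^iG$. This replaces $\mu^iR_i$ by $\mu^i[R_i]+O(\mu^{i+1})$, at the cost of at most $2n+4$ derivatives. After $j=\lfloor r/(4n+8)\rfloor$ steps we have, on any fixed bounded set, a symplectic map which is $O(\mu)$--close to the identity in $C^2$ and brings the Hamiltonian to the form
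\begin{equation}\label{nf}
\omega_*\cdot Y+\mu Z+O(\mu^{j+1}),\qquad Z=[Z]=Z_0+O(\mu),\qquad Z_0:=\tfrac12h''(y_*)Y\cdot Y+[f](y_*,x).
\end{equation}
The errors are in $C^2$ and uniform in $y_*$.

{\sl Confinement.} The projection of $Y$ on $\Lambda^\perp$ moves with speed $O(\mu^{j+1})$. In time $\mu^{1-j}$, therefore, $\omega_*\cdot Y$ changes by $O(\mu^2)$ and, by conservation of energy, $Z_0$ changes by $O(\mu)$. Let $\cK=\{Z_0\le E+1\}$ and choose $\varrho_1$ with $\cK\subset\{|Y|\le\varrho_1-1\}$ for all $y_*$. Since $Z_0\ge c|Y|^2-C$, there is $\varrho_2$ such that orbits starting with $|y-y_*|\le\varrho_1\mu$ keep $|y-y_*|\le\varrho_2\mu$ for $|t|\le\mu^{1-j}$. Let $U$ and $U'$ be the products with $\T^n$ of the neighborhoods of $\cR_*$ of radii $\varrho_1\mu$ and $\varrho_2\mu$. Then \eqref{conf} holds.

{\sl Growth.} Write $Y=\xi_1k_1+\xi_2k_2+\hat Y$, with $\hat Y$ orthogonal to $\Lambda$ for the form $h''(y_*)$, and $\varphi_i=k_i\cdot x$. Under the flow of $Z_0$, the vector $\hat Y$ is constant, $(\xi,\varphi)$ follows $\mathsf H_{y_*}$, and the remaining angles are given by quadratures. The exponents are those of $\mathsf H_{y_*}$ together with zeros. Hence Lemma~\ref{logt} applies to $\cK$ and to the time--one map $F_0$ of $Z_0$.

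In the variables $(Y,x-t\omega_*)$ and the time $\mu t$, the system \eqref{nf} is a time--dependent $O(\mu)$ perturbation of $Z_0$. Its successive time--one maps $F_i$ are thus $\sqrt\mu$--close to $F_0$. Apply the lemma with $\sigma=\sqrt\mu$ and with $4A$ in place of $A$, so that $k=\mu t_1$. On a subset of $B(y_*,\varrho_1\mu)\times\T^n$ of measure at least $c_1\mu^n$ we get
$$L(0,t_1)\ge c_1k-|\log\mu|-1\ge c_1k/2,$$
provided $A\ge2/c_1$.

The constants $c_1$ and $\sigma_{4A}$ depend on $y_*$. Outer measure is continuous along increasing unions. So there are $c_1,a>0$ such that, for each large $A$ and all small $\mu$, the last estimate holds for a set of $y_*$ of outer measure at least $a$. This set contains $c\mu^{2-n}$ points at mutual distance greater than $2\varrho_1\mu$. Adding their contributions gives \eqref{grow}.
\end{proof}

\section{The Structure Theorem}\label{sec:str}

In \S\S\ref{sec:str}--\ref{sec:proof} we allow $n\ge2$, the point $y_0$ is any interior point of $S$, and the angles range over $M=\R^n/\ell\Z^n$ with $\ell\ge2\pi$. Constants $c,C$ depend only on $h,S,y_0,r$, and not on $\ell$.

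\subsection{A random perturbation}

Choose $\rho_0>0$, with $B(y_0,4\rho_0)\subset S$, and finitely many $\psi_\alpha\in C_c^\infty(\R^n)$ such that:\footnote{To obtain (c), compose functions satisfying (a) and (b) with a smooth map, $C^0$--close to the identity, which collapses a small ball around $y_0$; then decrease $\rho_0$.}
\begin{itemize}
\item[(a)] every ball $B(y,4\rho_0)$ with $y\in S$ lies in one of the sets $\{\psi_\alpha=1\}$;
\item[(b)] on $\supp\psi_\alpha$ we have $\omega\neq0$, and any two values of $\omega$ form an angle smaller than $\pi/4$;
\item[(c)] every $\psi_\alpha$ is constant on $B(y_0,4\rho_0)$.
\end{itemize}
Let $\theta\in C^\infty(\R^n)$ be positive on the open unit ball and zero outside. For an integer $\la\ge1$ put $\delta=e^{-5\la}$, and fix a cubic grid in $M$ with mesh between $\delta/8n$ and $\delta/4n$. A {\sl cell of level $\la$} is a triple $Q=(\la,\alpha,x_Q)$ with $x_Q$ in this grid. Let the $P_Q$ be independent and uniformly distributed in the unit ball of the space of polynomials of degree at most $4$ on $\R^n$. Define
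\begin{equation}\label{g}
g(y,x):=\sum_Q\delta^{2r}\,\psi_\alpha(y)\,(\theta P_Q)\Big(\frac{x-x_Q}{\delta}\Big).
\end{equation}
We always have $\|g\|_{C^{2r-1}}\le C$. By (c), {\sl $g$ coincides with the potential $g(y_0,\cdot)$ on $B(y_0,4\rho_0)\times M$}.

\begin{theorem}[Structure Theorem]\label{str}
Let $r\ge r_1(n)$. There are $\vt=\vt(n,r)\ge1/(C_n\log^2r)$, with $C_n$ depending only on $n$, and $C_*>1$, independent of $\ell$, with the following property. Let
$$H=h+W+\sigma g,\qquad \|W\|_{C^r}\le1/C_*,\qquad 0<\sigma\le1/C_*,\qquad p\ge\max\{\ell,1/\sigma\},$$
where $W$ is not random. Then there is a random set $\cE_p\subset S\times M$, with
$$\mathbb E\,\meas\cE_p\le p^{-20},$$
such that the following holds for all $z\in(S\times M)\setminus\cE_p$ and $T>0$. If $L(s,t)\le\log p$ whenever $s,t\in[0,p]$ and $|t-s|\le T$, then
\begin{equation}\label{streq}
\Delta(a,t,b)\le C_*\log p\,\Big(1+\frac{b-a}T\Big)^{1-\vt}\qquad\text{for all }0\le a\le t\le b\le p .
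\end{equation}
The bound on the expectation remains true if the $P_Q$ of level less than $r\log p$ are fixed arbitrarily.
\end{theorem}

The idea is as follows. If an orbit segment crosses a cell only once, the polynomial of that cell acts as fresh noise. It then prevents a large value of $\Delta$, and it also prevents the segment from closing up. So a large $\Delta$ forces a close return, and each close return forces further returns, until the segment is highly repetitive. There are few repetitive segments, and by Yomdin's lemma their net growth is far smaller than the sum of the growths of their pieces. Hence one large value of $\Delta$ forces several others on shorter intervals, with a larger total. This cannot go on for long.

\subsection{Conventions and the reduced derivative}

Multiplying $H$ by a constant, which only affects $C_*$, we assume $|\omega|\le1/10$ on $\mathcal B$. We take $C_*$, hence $p$, as large as needed. The orbits then stay within $\rho_0$ of $S$, and $c\le|\dot x|\le1/9$. In $20$ units of time $\dot x$ changes by less than one percent, so
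\begin{equation}\label{straight}
|x(t)-x(s)|\ge c|t-s|\qquad\text{for }|t-s|\le20 .
\end{equation}
We put
$$\la_0:=\lceil r\log p\rceil,\qquad \bb:=40nr,\qquad m:=2^\nu\in[r^2,2r^2),$$
and $\la$ always denotes an integer $\ge\la_0$. The exceptional sets below are projections of Borel sets, hence measurable.

Let $N_z=\ker dH(z)/\R X_H(z)$, identified with the orthogonal complement of $\nabla H$ and $X_H$. The {\sl reduced derivative} is the symplectic map $N_{z(s)}\to N_{z(t)}$ induced by $D\phi^{t-s}$. Let $d(s,t)$ be the logarithm of its norm. Then $d$ is a pseudo--distance on the time axis, and $d(s,t)\le L(s,t)\le C|t-s|$. For an interval $I$ we write $|I|$ for its length and $\diam I$ for its $d$--diameter. The {\sl cancellations} are
$$\cc(a,t,b):=d(a,t)+d(t,b)-d(a,b),\qquad \cc(I):=\max\{\cc(a,t,b):\ a\le t\le b\ \text{in } I\}.$$

\begin{lemma}\label{near}
Let $s,t\in I$.

{\rm(i)} $\|D\phi^{t-s}(z(s))\|\le C(1+|I|)^2e^{\diam I}$.

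{\rm(ii)} Let $|I|\le2p$, $K\ge p^3e^{\diam I}$ and $|w-z(s)|\le K^{-3}$. Then $|\phi^{t-s}(w)-z(t)|\le K|w-z(s)|$, and $\|D^j\phi^{t-s}(w)\|\le K^{3j-2}$ for $1\le j\le r-1$.
\end{lemma}

\begin{proof}
(i) With respect to $X_H$, $N$ and $\nabla H/|\nabla H|^2$, the derivative over a time at most one is block triangular. Its diagonal blocks are $1$, the reduced derivative, and $1$, and the other blocks are bounded. Multiplying at most $|I|+1$ such matrices gives the claim.

(ii) Let $K_0\le CK/p$ be the bound in (i), and $e(t)=|\phi^{t-s}(w)-z(t)|$. Variation of constants gives $e(t)\le K_0e(s)+CK_0|\int_s^te^2|$. As $pK_0^2e(s)$ is small, $e(t)\le2K_0e(s)$. For the same reason all the propagators over $I$ of the equation linearized along the new orbit are bounded by $2K_0$. For $j\ge2$, $D^j\phi$ solves this equation with a forcing term made of products of at least two derivatives of lower order. By induction the forcing is at most $CK^{3j-4}$, and $CpK_0\le K^2$.
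\end{proof}

\section{Geometry of returns}\label{sec:ret}

A pair of times $(s,t)$ is a {\sl $\la$--return} if $|s-t|\ge1$ and $|z(s)-z(t)|\le e^{-\la}$.

A {\sl passage} through the cell $Q=(\la,\alpha,x_Q)$ is a time interval $[t_-,t_+]$ such that $|x(t_-)-x_Q|=2\delta$, the ray from $x(t_-)$ in the direction $\dot x(t_-)$ meets $B(x_Q,\delta/2)$, $\psi_\alpha=1$ on $B(y(t_-),\rho_0)$, and $t_+$ is the next time at which $|x-x_Q|=2\delta$. The passage is {\sl clean in $I$} if it is contained in $I$ and
$$z(s)\notin\supp\psi_\alpha\times\bar B(x_Q,\delta)\qquad\text{for all } s\in I\setminus[t_-,t_+].$$

\subsection{Existence of clean passages}

\begin{lemma}\label{clean}
Let $t\in I\subset[0,p]$ and $|I|\ge1$. In each of the following cases there is a passage of level $\la$, clean in $I$, with $|t_--t|\le1$.

{\rm(i)} No $s\in I$ forms a $\la$--return with $t$.

{\rm(ii)} $I=[t,u]$, the pair $(t,u)$ is a $3\la$--return, and no $s\in[t+1,u-1]$ forms a $\la$--return with $t$.
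\end{lemma}

\begin{proof}
We may assume $[t,t+1/2]\subset I$, reversing time if necessary in case (i). Choose $\alpha$ with $\psi_\alpha=1$ on $B(y(t),2\rho_0)$. The arc $\gamma=x([t+e^{-2\la},t+2e^{-2\la}])$ has length at least $ce^{-2\la}$, and its $3\delta$--neighborhood lies in the ball $B(x(t),e^{-2\la})$. By \eqref{straight} this ball is visited at most $p+1$ times during $I$, and each visit lasts $O(e^{-2\la})$.

Consider a visit not containing $t$ nor, in case (ii), $u$. Suppose that $y(s)\in\supp\psi_\alpha$ at some time $s$ of the visit. Since $(s,t)$ is not a $\la$--return, $|y(s)-y(t)|\ge e^{-\la}/2$. Up to $O(e^{-2\la})$, both momenta lie on the same level of $H(\cdot,x(t))$, whose Gauss map is bi--Lipschitz by convexity. So the two velocities form an angle at least $ce^{-\la}$, which by (b) is smaller than $\pi/2$. Along the two arcs the directions vary only by $O(e^{-2\la})$. Therefore the part of $\gamma$ within $2\delta$ of this visit has length at most $C\delta e^\la=Ce^{-4\la}$.

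In case (ii), the visit ending at $u$ satisfies $(x(s)-x(t))\cdot\dot x(t)\le e^{-3\la}$, so it stays at distance at least $ce^{-2\la}$ from $\gamma$.

Since $Cpe^{-4\la}<ce^{-2\la}$, some point of $\gamma$ is more than $2\delta$ away from all these visits. A grid point $x_Q$ within $\delta/4$ of it gives the required passage.
\end{proof}

\subsection{The effect of one passage}

Fix a cell $Q$ of level $\la\ge\la_0$ and all the polynomials except $P=P_Q$. Let $H^\circ$ be the Hamiltonian with $P=0$. Fix the entrance point $z_-=(y_-,x_-)$ of a passage through $Q$. The exit point $z_+$ and the reduced derivative $\Theta:N_{z_-}\to N_{z_+}$ are functions of $P$.

\begin{lemma}\label{one}
{\rm(i)} The law of $z_+$ has density at most $\delta^{-6nr}$ with respect to the flux measure on $\{H^\circ=H^\circ(z_-),\ |x-x_Q|=2\delta\}$.

{\rm(ii)} For every unit vector $v\in N_{z_-}$, every measurable field of unit vectors $u(z_+)\in N_{z_+}$ and every $\tau>0$, we have $\mathbb P\big(|u(z_+)\cdot\Theta v|\le\tau\big)\le\delta^{-3r}\tau$.
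\end{lemma}

\begin{proof}
Put $x=x_Q+\delta X$ and divide time by $\delta$. Near the passage the Hamiltonian is
$$H^\circ(y,x_Q+\delta X)+\kappa\,\theta(X)P(X),\qquad \kappa:=\sigma\delta^{2r}\ge\delta^{2r+1}.$$
The first term is $O(\delta)$--close in $C^{r-1}$ to the convex function $h_Q(y)=H^\circ(y,x_Q)$, whose orbits are straight lines. Let $e=h_Q'(y_-)$. Label the nearby $H^\circ$--orbits of energy $H^\circ(z_-)$ by the components $\zeta$ of $(y,X)$ orthogonal to $e$ at the crossing of $X\cdot e=0$. These are symplectic coordinates. Let $\zeta_0$ label the orbit of $z_-$.

The passage defines a map $\cS_P$ from incoming to outgoing labels. It depends smoothly on $\kappa P$, and $\cS_0$ is the identity. By variation of constants, its first--order term is $\kappa$ times the Hamiltonian vector field of
$$G_P(\zeta):=\int(\theta P)(X(s;\zeta))\,ds,$$
the integral being taken along the unperturbed orbit $\zeta$. Hence, on any fixed ball of polynomials, the map
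$$F=(F_1,F_2):\ P\mapsto\kappa^{-1}\big(\cS_P(\zeta_0)-\zeta_0,\ D\cS_P(\zeta_0)-{\rm Id}\big)$$
is $o(1)$--close in $C^1$, uniformly as $p\to\infty$, to the linear map $F^0(P)=(J\nabla G_P(\zeta_0),J\nabla^2G_P(\zeta_0))$. Here $J$ is the standard symplectic matrix and $G_P$ is computed along the straight lines of $h_Q$.

Use affine coordinates $(s,w)$ for $X$, with $w\in e^\perp$, in which the line $\zeta_0$ is $s\mapsto(s,0)$. A tangent vector $v$ at $\zeta_0$ displaces this line transversally by an affine function $w_v(s)$. The map $v\mapsto w_v$ is bounded below, because $h_Q''$ is positive definite on $e^\perp$. The line passes within $2/3$ of the origin. Consequently:
\begin{itemize}
\item for $P=w_v(s)\cdot w$ we have $dG_P(v)=\int\theta|w_v|^2\ge c|v|^2$;
\item for $P=(w_u(s)\cdot w)(w_v(s)\cdot w)$ we have $dG_P=0$ and
$$d^2G_P(u,v)=\int\theta\big(|w_u|^2|w_v|^2+(w_u\cdot w_v)^2\big)\ge c|u|^2|v|^2 .$$
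\end{itemize}
By the first fact, $F_1^0$ is onto, with bounded right inverse. Let $\pi$ be the orthogonal projection on $\ker F_1^0$. Then $(F_1(P),\pi P)$ is a system of coordinates, $C^1$--close to a linear one, on a box of bounded size containing the image of the unit ball. In these coordinates the law of $P$ has bounded density. So $\cS_P(\zeta_0)$ has density at most $C\kappa^{2-2n}$. Undoing the rescaling costs at most a factor $C\delta^{2-2n}$, and (i) follows.

For (ii), fix $F_1$. This fixes $z_+$, hence $u$. By the second fact, for any two unit vectors $\hat u,\hat v$ there is a direction in $\ker F_1^0$ along which $\hat u\cdot D\cS_P(\zeta_0)\hat v$ has derivative at least $c\kappa$ throughout the box. By Fubini, this quantity has modulus at most $\tau'$ with probability at most $C\tau'/\kappa$. The identifications of $N_{z_\pm}$ with the $\zeta$--space depend only on $z_\pm$; they and their inverses are bounded by $C/\delta$. Taking $\tau'=C\delta^{-2}\tau$ gives (ii).
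\end{proof}

\subsection{Returns force further returns}

\begin{proposition}\label{rules}
Outside a random set of expected measure at most $p^{-21}$, the following holds. If $[a,b]\subset[0,p]$ has a clean passage $[t_-,t_+]$ of level $\la\ge\la_0$, then
$${\rm(i)}\ \ |z(a)-z(b)|>e^{-\bb\la};\qquad\quad{\rm(ii)}\ \ \cc(a,t,b)\le\bb\la\ \text{ for } t\in[a,b],\ |t-t_-|\le1 .$$
\end{proposition}

\begin{proof}
Fix $Q$, the other polynomials and $z_-$, as above. Since the passage is clean, the orbit is the $H^\circ$--orbit of $z_-$ on $[a,t_-]$, and the $H^\circ$--orbit of $z_+$ on $[t_+,b]$.

Let $\rho=e^{-\bb\la}$. If (i) fails, the forward $H^\circ$--orbit of $z_+$ spends a time at least $c\rho$, before time $p+1$, in the $2\rho$--neighborhood of the backward $H^\circ$--orbit of $z_-$ of length $p$. This neighborhood does not depend on $P$, and it has measure at most $Cp\rho^{2n-2}$ in the energy level. An orbit leaves $B(x_Q,2\delta)$ at most once per unit time. So the points $z_+$ in question have flux measure at most $Cp^2\rho^{2n-3}\le Cp^2\rho$, and probability at most $Cp^2\rho\,\delta^{-6nr}$.

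For integers $0\le i,j\le p$, let $A_-$ and $A_+$ be the reduced derivatives of $H^\circ$ over the $i$ units of time before $z_-$ and the $j$ units after $z_+$. Then
$$\|A_+\Theta A_-\|\ge\|A_+\|\,\|A_-\|\,|u\cdot\Theta v|,$$
where $v$ is the direction of the image of the vector most expanded by $A_-$, and $u=u(z_+)$ is the direction most expanded by $A_+$. If (ii) fails, then $|u\cdot\Theta v|\le C\rho$ for some $i,j$. This has probability at most $Cp^2\rho\,\delta^{-3r}$.

By invariance of the volume, the initial points whose orbit reaches a set of entrance points within time $p$ have measure at most $Cp$ times the area of that set. There are at most $C(p/\delta)^n$ cells of level $\la$. By Fubini, the expected measure of the points which fail at level $\la$ is at most $Cp^{n+3}\delta^{-n-6nr}e^{-\bb\la}\le e^{-\la}$. Now sum over $\la\ge r\log p$.
\end{proof}

\begin{corollary}\label{chain}
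Outside the same set, let $0\le u<u'\le p$ be a $\bb(2\bb)^\nu\la$--return. Then for every $t\in[u,u']$ there are $m$ times $s\in[u,u']$, at mutual distance at least $1$, with $|z(s)-z(t)|\le me^{-\la}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{rules}(i), $[u,u']$ has no clean passage of level $(2\bb)^\nu\la$. By Lemma~\ref{clean}(i), $t$ belongs to a $(2\bb)^\nu\la$--return inside $[u,u']$.

Next, if $s<s'$ is a $2\bb\la'$--return with $\la'\ge\la_0$, then $[s,s']$ has no clean passage of level $2\la'$. By Lemma~\ref{clean}(ii), some $s''\in[s+1,s'-1]$ forms a $2\la'$--return with $s$. Then $(s,s'')$ and $(s'',s')$ are both $\la'$--returns. After $\nu$ rounds of such splittings we have a chain of $2^\nu=m$ consecutive $\la$--returns with one end at $t$.
\end{proof}

\section{Proof of the Structure Theorem}\label{sec:proof}

\subsection{Repetitive intervals have little net growth}

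Given $\la$ and a compact interval $J\subset[0,p]$, let $t_0=\min J$, and let $t_{i+1}$ be the first time in $J$ after $t_i$ with $d(t_i,t_{i+1})=\la$. Let $k=k(J,\la)$ be the last index obtained; note that $k<p$. These times cut $J$ into $k+1$ {\sl blocks}, each of diameter at most $2\la$.

We call $J$ {\sl $\la$--repetitive} if $\diam J\ge12m\la$ and, for every $t\in J$, there are $m$ times $s\in J$, at mutual distance at least $1$, with $|z(s)-z(t)|\le e^{-40m\la}$. In this case $k\ge m$. The next statement involves no randomness.

\begin{proposition}\label{rep}
Outside a set of measure at most $p^{-21}$, every $\la$--repetitive interval with $\la\ge\la_0$ satisfies
$$\diam J\le16\,k\la/r .$$
\end{proposition}

\begin{proof}
{\sl Step 1: for each $t\in J$, at least $m$ different blocks contain a time $s$ with $|z(s)-z(t)|\le e^{-30\la}$.}

This is clear unless two of the $m$ given times, $s$ and $s+\tau$, lie in the same block. In that case there is $u\in J$ with $d(s,u)=6m\la$. Say $u>s$, the other case being symmetric, and take the first such $u$. Apply Lemma~\ref{near}(ii) to $[s,u]$ with $K=e^{13m\la}$ and $w=z(s+\tau)$. It gives $|z(v+\tau)-z(v)|\le2e^{-27m\la}$ for $v\in[s,u]$. Since $\tau\ge1$, all the times $s_q=s+q\tau$ in $[s,u]$ satisfy $|z(s_q)-z(t)|\le e^{-30\la}$.

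The same lemma on $[s,s+\tau]$, with $K=e^{3\la}$ and $w=z(s_q)$, gives $d(s_q,v)\le3\la$ for $v\in[s_q,s_q+\tau]$. If the $s_q$ met fewer than $m$ blocks, we would have $d(s,u)\le m(2\la+3\la)$, which is false.

\smallskip
{\sl Step 2: coding.} Select each block independently with probability $(\log m)/m$. For a given $i$, the $m$ blocks attached to $t_i$ by Step 1 are all missed with probability at most $1/m$; if so, add one of them. This shows that there is a family of at most $(k+1)(1+\log m)/m$ {\sl reference blocks} which come within $e^{-30\la}$ of every $z(t_i)$.

Fix an $e^{-16\la}$--dense set of at most $e^{33n\la}$ points in phase space, and approximate the initial point of each reference block by a point $w$ of this set. Let $K=e^{3\la}$ and $\rho=K^{-4}$. Lemma~\ref{near}(ii) holds with this $K$ on every block, even if enlarged by $10$ units of time at both ends. So for each $i$ there are one of the points $w$ and $u_i\in[0,p]$ with $|z(t_i)-\phi^{u_i}(w)|\le2e^{-13\la}$.

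Put $\zeta_i=\phi^{\lfloor u_i\rfloor}(w)$. Let $\Sigma_i$ be the local hyperplane through $\zeta_i$ on which the displacement in $x$ is orthogonal to the velocity at $\zeta_i$. The orbit crosses $\Sigma_i$ within $\rho/2$ of $\zeta_i$, at a time $t_i'$ with $|t_i'-t_i|\le2$.

The {\sl code} of $J$ consists of the list of the points $w$ and, for each $i$, of $\lfloor t_i\rfloor$, $\lfloor u_i\rfloor$ and the position in the list of the point $w$ used. It determines all the $\zeta_i$ and $\Sigma_i$. Recall that $m\ge r^2$ and $\log p\le\la/r$. For $r\ge r_1(n)$, the number of codes with given $k$ and $\la$ is therefore at most
$$e^{33n\la(k+1)(1+\log m)/m}\,(p+1)^{3(k+1)}\le e^{5k\la/r}.$$

{\sl Step 3: the measure of a code.} Fix a code and one orbit having it. Let $F_i:\Sigma_i\to\Sigma_{i+1}$ be the Poincar\'e maps along this orbit, in orthonormal coordinates centered at its crossing points and magnified by $1/\rho$. By Lemma~\ref{near}(ii), $F_i$ is defined on the ball of radius $2$ and
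$$\|D^jF_i\|\le CK^{3j-2}\rho^{j-1}\le CK,\qquad1\le j\le r-1 .$$
Any other orbit with this code crosses each $\Sigma_i$ in the unit ball. Its flight times differ from those of the chosen orbit by at most $10$, so by \eqref{straight} its crossing points are related by the maps $F_i$.

Suppose that such an orbit has $d(t_i,t_j)\ge15k\la/r$ for some $i<j$. Then at its crossing point some partial derivative of $F_{j-1}\circ\dots\circ F_i$ has norm at least $ce^{15k\la/r}$. Apply Yomdin's Lemma~\ref{yom} on the lines in that coordinate direction, noting that $CK^{1/(r-1)}\le e^{4\la/r}$. We find that these crossing points have measure at most $Ce^{-11k\la/r}$ in $\Sigma_i$. As $t_i'$ is known up to a bounded error, the same bound holds for the initial points.

Summing over $i,j$, the codes, $k\ge m$ and $\la\ge\la_0$, we obtain a total measure at most $\sum Cp^2e^{-6k\la/r}\le p^{-21}$. Outside this set, $\diam J\le15k\la/r+2\la\le16k\la/r$.
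\end{proof}

\subsection{One large cancellation forces several}

Let $\cE_p$ be the union of the exceptional sets of Propositions~\ref{rules} and~\ref{rep}. Only cells of level at least $\la_0$ were used to estimate its measure. Fix $z\notin\cE_p$ and put
$$R:=82\,m\,\bb^2(2\bb)^\nu,\qquad D_0:=R^2\la_0 .$$
The essential point is that $\log R\le C_n\log^2r$, which is much smaller than $r$.

\begin{lemma}\label{split}
If $I\subset[0,p]$ and $D:=\cc(I)\ge D_0$, there are intervals $I_i\subset I$ with disjoint interiors such that
$$\cc(I_i)\ge D/R^2,\qquad \sum_i\cc(I_i)\ge4D .$$
\end{lemma}

\begin{proof}
Let $\cc(a,t,b)=D$. Put $\la=\lfloor D/R\rfloor$ and $\la^*=\bb(2\bb)^\nu\,41m\la$, so that $\bb\la^*\le D/2$. Let $\mathcal U$ be the union of the intervals $[u,u']\subset[a,b]$ whose endpoints form a $\la^*$--return. It is compact. If $s\in[a,b]\setminus\mathcal U$, then $\cc(a,s,b)\le D/2$, by Lemma~\ref{clean}(i) and Proposition~\ref{rules}(ii).

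The function $s\mapsto\cc(a,s,b)$ is $2$--Lipschitz for $d$, vanishes at $a$ and equals $D$ at $t$. Hence $t$ lies in a component $J$ of $\mathcal U$ with $\diam J\ge D/4\ge12m\la$. By Corollary~\ref{chain}, $J$ is $\la$--repetitive. Proposition~\ref{rep} now gives
\begin{equation}\label{many}
k\la\ge rD/64,\qquad d(t_0,t_k)\le k\la/4 .
\end{equation}

Set $t_i=t_k$ for $i>k$, and $V_j=\sum_{i\ge0}d(t_{i2^j},t_{(i+1)2^j})$. Then $V_0=k\la$, while $V_j\le k\la/4$ for large $j$. The difference $V_j-V_{j+1}$ is a sum of at most $k2^{-j}$ cancellations, each at most $D\le2R\la$, on intervals with disjoint interiors.

Let $j_0=\lceil\log_2(16R)\rceil$. The differences with $j\ge j_0$ add up to at most $k\la/4$. So $V_j-V_{j+1}\ge k\la/(2j_0)$ for some $j<j_0$. In this sum discard the terms smaller than $\la/(4j_0)$. Each remaining term is at least $D/R^2$. By \eqref{many} they add up to at least
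$$\frac{k\la}{4j_0}\ge\frac{rD}{256\,j_0}\ge4D,$$
provided $r\ge r_1(n)$.
\end{proof}

\subsection{Conclusion of the proof}

Define $\beta$ by $R^{2\beta}=2$, and let $\vt=\beta/(1+\beta)$. The ratio $\cc(I)^{1+\beta}/|I|$ is bounded on subintervals of $[0,p]$, because $\cc(I)\le C|I|$. In Lemma~\ref{split} we have $\sum\cc(I_i)^{1+\beta}\ge2D^{1+\beta}$. So the ratio of some $I_i$ is at least twice that of $I$.

Start from any $I$ with $\cc(I)\ge D_0$. After finitely many steps we reach an interval $I'$ with a larger ratio and with $\la_0\le\cc(I')<D_0$. We have $|I'|>T$, since otherwise $\cc(I')\le2\log p<\la_0$. Therefore, for every $I\subset[0,p]$,
$$\cc(I)\le D_0\,(1+|I|/T)^{1-\vt}.$$

Finally, if $[s,t]\subset I$ then $\diam[s,t]\le d(s,t)+2\cc(I)$. By Lemma~\ref{near}(i),
$$d(s,t)\le L(s,t)\le d(s,t)+2\cc(I)+3\log p .$$
Thus $\Delta(a,t,b)\le5\cc([a,b])+6\log p$, which proves \eqref{streq}. \qed

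\section{Proof of the Main Theorem}

We prove Theorems~\ref{main} and~\ref{mainpot} together. Constants may now depend on $f$, but not on $\e$ or $A$. Let $\cM$ be the invariant set of the points whose whole orbit lies in $O\times\T^n$, and put
$$\cL(t):=\frac1t\int_{\cM}L(0,t).$$
By the subadditive ergodic theorem, $\cL(t)\to\int_\cM\chi$. Let $U$, $U'$ and $t_1$ be as in Proposition~\ref{finite}.

In the case of $\cA^r$ we have $U\subset\cM$, by conservation of energy. In the case of $\cA^r_{\rm pot}$, the actions move by more than $\rho_0$ along the orbit of any point of $U\setminus\cM$. So, given a constant $c_3>0$, we only need to consider those $\e$ for which $\meas(U\setminus\cM)\le c_3\e$. By \eqref{gron}, $L(0,t_1)\le C\sqrt\e\,t_1$. If $c_3$ is small, \eqref{grow} then gives, in both cases,
\begin{equation}\label{start}
\int_{U\cap\cM}L(0,t_1)\ge\tfrac12c_2\,\e^{3/2}t_1 .
\end{equation}

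\subsubsection*{From logarithmic to polynomial times}

Choose $j$ with $t_2:=2^jt_1\in[\e^{-4/\vt},2\e^{-4/\vt})$. Since $1/\vt\le C_n\log^2r$, we have $t_2\le\e^{-r/(20n)}$ if $r\ge r_0(n)$. Use (P2) with $p\in[t_2,2t_2)$ on all the dyadic subintervals of $[0,t_2]$ of length at least $2t_1$. On $\cM$, outside a set of measure $p^{-10}$,
$$\sum_{i=0}^{2^j-1}L(it_1,(i+1)t_1)-L(0,t_2)\le C|\log\e|\sum_{l=1}^j2^{j-l}(2^lA)^{1-\vt}\le CA^{-\vt}\sqrt\e\,t_2 .$$
On the exceptional set the left side is at most $Ct_2$.

Integrate this inequality over $U'\cap\cM$. By \eqref{conf}, this set has measure at most $C\e$ and contains $\phi^{-it_1}(U\cap\cM)$ for $0\le i<2^j$. Using $L\ge0$ and \eqref{start}, we get
$$\cL(t_2)\ge\big(\tfrac12c_2-CA^{-\vt}\big)\e^{3/2}-C\e^{10}.$$
Fix $A$ so large that, for small $\e$, the right side is at least $c_2\e^{3/2}/4$.

\subsubsection*{From polynomial to infinite times}

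For $t\ge t_2$, the invariance of $\cM$ and (P2), with $p\in[2t,4t)$, give
$$\cL(t)-\cL(2t)=\frac1{2t}\int_\cM\Delta(0,t,2t)\le Ct^{-\vt}\log t .$$
The sum of these terms over $t=2^it_2$, $i\ge0$, is at most $Ct_2^{-\vt/2}\le C\e^2$. Hence $\int_\cM\chi\ge c_2\e^{3/2}/5$ for small $\e$. Since $\chi\le C\sqrt\e$, the set $\{\chi>0\}$ has measure at least $c\e$. \qed

\appendix

\section{Properties of the class $\cP_r$}\label{app:class}

We prove Proposition~\ref{prev}. Property (P1) defines a Borel set, because $\chi$ is a Borel function of the point and of the Hamiltonian. Property (P2) defines an $F_\sigma$ set, because the violation of \eqref{P2} by an orbit segment in $O\times\T^n$ is an open condition. So it suffices to show that each property is prevalent.

\subsection{Property (P2) is prevalent}

Fix $f_0$ and let $f=f_0+g$, with $g$ as in \eqref{g} and $\ell=2\pi$. For potentials take $f_0+g(y_0,\cdot)$, which is the same function on $O\times\T^n$. Apply Theorem~\ref{str} with $W=\e f_0$, $\sigma=\e\le\e_1$ and $p\ge1/\e$, where $\e_1=\e_1(f_0)$ is small. By \eqref{gron} we may take $T=c|\log\e|/\sqrt\e$ for all orbits. Let $X_{p,\e}$ be the measure of the set of points of $S\times\T^n$ which violate \eqref{P2}. For a suitable constant in \eqref{P2}, we get $\mathbb EX_{p,\e}\le p^{-20}$, conditionally on the cells of level less than $r\log p$.

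To treat all $\e$ at once we use concentration of measure. Changing one $P_Q$ affects only the orbits which meet $\{|x-x_Q|\le\delta\}$ during $[0,p]$. So it changes $X_{p,\e}$ by at most $c_Q=Cp\delta^{n-1}$. There are at most $C\delta^{-n}$ cells of each level. Since $n\ge3$,
$$\sum_{{\rm level}\,\ge\, r\log p}c_Q^2\le Cp^2\sum_{\la\ge r\log p}e^{-5\la(n-2)}\le Cp^{2-5r}.$$
The bounded differences inequality \cite{McD} states that $\mathbb P(X\ge\mathbb EX+\tau)\le\exp(-2\tau^2/\sum c_Q^2)$; it extends to countably many variables by martingale convergence. It gives $\mathbb P(X_{p,\e}>p^{-10})\le e^{-p^3}$ for large $p$.

By the Borel--Cantelli lemma, almost surely $X_{p,\e}\le p^{-10}$ for all large powers of two $p$ and all $\e$ in an $e^{-p^2}$--net of $[1/p,\e_1]$. By Gronwall's inequality, changing $\e$ by $e^{-p^2}$ changes $L(s,t)$ by at most $1$ for $s,t\in[0,p]$. So (P2) holds with a larger constant, and with $\e_0$ so small that every $p\ge1/\e_0$ is large. \qed

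\subsection{Chaotic potentials in two degrees of freedom}

\begin{proposition}\label{two}
Let $r\ge r_1(2)+3$ and $\eta>0$. There are $\sigma>0$ and a random $V\in C^r(\T^2)$ with compact range such that the following holds. For every symmetric matrix $G$ with $\|G-{\rm Id}\|\le\sigma$ and every $V'$ with $\|V'\|_{C^{r-3}}\le\sigma$, the Hamiltonian
$$H=\tfrac12G\xi\cdot\xi+V(\varphi)+V'(\varphi)$$
is chaotic with probability at least $1-\eta$.
\end{proposition}

\begin{proof}
{\sl Step 1: a model map.} Katok \cite{Ka} constructed a smooth area preserving diffeomorphism of the unit disc, infinitely tangent to the identity at the boundary, with a positive exponent almost everywhere. Extend it to a map $F_0$ of the plane by rotating each circle $|Z|=\varrho>1$ by an angle $\alpha(\varrho)$, where $\alpha\in C_c^\infty(1,4)$ and $\alpha'\ne0$ on $[2,3]$. By Smale's theorem \cite{Sm} and Moser's argument, a compactly supported area preserving diffeomorphism of a disc is Hamiltonian. So $F_0$ is the period map of a smooth $2\pi$--periodic Hamiltonian $\Gamma(Z,t)$ supported in $|Z|<4$.

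Write $\Gamma=\int\hat\Gamma(\zeta,t)e^{{\rm i}\zeta\cdot Z}d\zeta$ and $e_\gamma=(\cos\gamma,\sin\gamma)$. By passing to polar coordinates we see that the smooth function
$$v(s,\gamma,t):=2\pi\,{\rm Re}\int_0^\infty\hat\Gamma(\varrho e_\gamma,t)\,e^{{\rm i}\varrho s}\varrho\,d\varrho$$
satisfies
\begin{equation}\label{radon}
\frac1{2\pi}\int_0^{2\pi}v(Z\cdot e_\gamma,\gamma,t)\,d\gamma=\Gamma(Z,t).
\end{equation}

{\sl Step 2: a narrow channel.} Let $\Omega$ be a large integer, $\sigma=\Omega^{-6}$, $\varphi_2=\Omega^{-5/2}X$ and $\xi_2=\Omega^{-3/2}Y$. Define
$$V_\Omega:=\Omega^{-4}\big(\tfrac12\Omega X^2+v(X,\Omega\varphi_1,\varphi_1)\big)\qquad\text{for }|X|\le10,$$
and cut it off smoothly so that it vanishes for $|X|\ge11$. Let $\|V-V_\Omega\|_{C^{r-3}}\le\sigma$. On an energy level with $|H-\frac12|\le\sigma$, solve for $\xi_1>0$ and use $t=\varphi_1$ as time. Up to a constant, the Hamiltonian for $(X,Y)$ is
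$$-\Omega^4\xi_1=\tfrac12\Omega(X^2+Y^2)+v(X,\Omega t,t)+O(\Omega^{-2}),$$
with the error in $C^7$ with respect to $(X,Y)$. In the frame rotating with frequency $\Omega$ it becomes $v(Z\cdot e_{\Omega t},\Omega t,t)+O(\Omega^{-2})$. By one step of averaging and \eqref{radon}, its flow over one period is $O(1/\Omega)$--close to that of $\Gamma$, in $C^5$ on $|Z|\le6$. In particular the return map to $\varphi_1=0$ is $O(1/\Omega)$--close to $F_0$.

By the twist theorem in class $C^5$ \cite{Ru}, the return map has an invariant circle around the annulus $2<|Z|<3$. Let $\cM$ be the set of points with $|H-\frac12|\le\sigma$ whose orbit stays in $\{X^2+Y^2\le25,\ \xi_1>0\}$. It is compact and invariant, and it contains all the orbits of these energies which cross $\varphi_1=0$ in the unit disc. Its measure is of order $\Omega^{-10}$, and on it $\xi$ is close to $(1,0)$.

{\sl Step 3: the random part.} Dilate the angles and time by $\Omega^4$. This changes $L$ by $O(\log\Omega)$, and it makes $V_\Omega$ small in $C^r$ on the torus of side $\ell=2\pi\Omega^4$. We are now in the setting of \S\ref{sec:str}, with $n=2$, $h=|\xi|^2/2$, $y_0=(1,0)$, and $r-3$ in place of $r$. Let
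$$V:=V_\Omega+\Omega^{-5r}g(y_0,\Omega^4\varphi).$$
Then $V$ has compact range in $C^r$ and $\|V-V_\Omega\|_{C^r}\le\sigma$. Near $\cM$, the dilated $H$ coincides with the Hamiltonian of Theorem~\ref{str}. By Markov's inequality, with probability at least $1-\eta$ we have $\meas\cE_p\le p^{-10}$ for all powers of two $p\ge\Omega^{5r}$. Assume that this is the case.

{\sl Step 4: positivity.} We return to the original variables; constants do not depend on $\Omega$ or $A$. By Step 2 and Lemma~\ref{near}(i), $L(s,t)\le C(\log\Omega+|t-s|)$ on $\cM$. For $t\ge\log\Omega$ apply \eqref{streq} with $T=\Omega^4\log\Omega$ and $p$ of order $\Omega^{C'}t$, where $C'$ is a large constant. Outside a subset of $\cM$ of relative measure at most $1/p$,
$$\Delta(0,t,2t)\le C\log(\Omega t)\,(t/\log\Omega)^{1-\vt}.$$
Let $\cL(t)$ be the mean of $L(0,t)/t$ over $\cM$. For $t=u\log\Omega$ with $u\ge1$, it follows that $\cL(t)-\cL(2t)\le Cu^{-\vt/2}$.

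On the other hand, apply Lemma~\ref{logt} on each energy level to the return map, with $\cK$ the unit disc. It gives $\cL(t)\ge c-C/A$ at a time $t$ of order $A\log\Omega$. Summing over the doublings of this time, we find that the mean of $\chi$ over $\cM$ is at least $c-C/A-CA^{-\vt/2}$. This is positive if we first choose $A$, and then $\Omega$, large enough.
\end{proof}

\subsection{Property (P1) is prevalent}

Choose $a=(a_1,a_2,0,\dots,0)$ orthogonal to $e_1$, and of the same length, for the form $h''(y_0)$. The vectors
$$k_1^N=(N,1,0,\dots,0),\qquad k_2^N=(\lfloor a_1N\rfloor,\lfloor a_2N\rfloor,1,0,\dots,0)$$
form a basis of $\Z^n$ together with $e_1,e_4,\dots,e_n$. Divided by $N$, they tend to $e_1$ and $a$, which are orthogonal to $\omega(y_0)$. So, for a suitable $C_0$ and all large $N$, their resonance meets $B(y_0,C_0/N)$ in a nonempty relatively open set $\cR_N$. On $\cR_N$ the matrix of the quadratic part of \eqref{sec} is a positive multiple of ${\rm Id}+O(1/N)$.

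For $j\in\Z^2\setminus\{0\}$ put $k(j,N)=j_1k_1^N+j_2k_2^N=N(j_1e_1+j_2a)+O(|j|)$, and define
$$\Pi_N(f):=N^r\sum_{j\ne0}|j|^{r-3}\sup_{y\in\cR_N}|f_{k(j,N)}(y)| .$$
We claim that the average of $\Pi_N(f)$ over $\bar N\le N\le2\bar N$ tends to zero as $\bar N\to\infty$, uniformly for $\|f\|_{C^r}\le1$.

Indeed, the $j$--th term is at most $C|j|^{-3}$, so it suffices to treat a fixed $j$. By Sobolev's inequality on $B=B(y_0,C_0/\bar N)$, $\sup_B|f_k|^2$ is at most $C$ times the mean over $B$ of $\sum_{|\alpha|\le n}\bar N^{-2|\alpha|}|\partial_y^\alpha f_k|^2$. Parseval's identity then gives
$$\sum_{|k|\ge c\bar N}\bar N^{2r}\sup_B|f_k|^2\le C .$$
The map $N\mapsto k(j,N)$ is boundedly many to one. So the average of the $j$--th term is $O(\bar N^{-1/2})$, and the claim follows.

Let $V_i$ and $\sigma_i$ be given by Proposition~\ref{two} with $\eta=1/i$, and put
$$\hat g(x):=\sum_{i\ge1}\gamma_i\,N_i^{-r}\,V_i(k_1^{N_i}\cdot x,\,k_2^{N_i}\cdot x).$$
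Here $\gamma_i>0$ is so small that the $i$--th term has $C^r$ norm at most $2^{-i}$, whatever $N_i$ is. The integer $N_i$ is uniform in $[\bar N_i,2\bar N_i]$, and all the $V_i$ and $N_i$ are independent. By the claim we can choose $\bar N_i$ so large that
$$\|f\|_{C^r}\le i\quad\Longrightarrow\quad\mathbb P\big(\Pi_{N_i}(f)>\gamma_i\sigma_i\big)\le1/i,$$
that the error $O(1/N_i)$ above is at most $\sigma_i$, and that $\cR_{N_i}\subset B(y_0,\rho_0)$. The random function $\hat g$ is a potential, with compact range in $C^r$.

Given $f_0$, take $i\ge\|f_0\|_{C^r}+1$. Condition on all the terms of $\hat g$ but the $i$--th, and absorb them into $f_0$. With probability at least $1-1/i$, the integer $N_i$ is such that the following holds for all $y\in\cR_{N_i}$: after dropping a constant and rescaling momenta and time, $\mathsf H_y$ has the form considered in Proposition~\ref{two}, with $V=V_i$. By Fubini, the expected proportion of the $y\in\cR_{N_i}$ at which $\mathsf H_y$ is chaotic is then at least $1-1/i$. So $f_0+\hat g$ fails (P1) with probability at most $2/i$. Since $i$ is arbitrary, (P1) holds almost surely. \qed

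\section{Miscellanea}\label{app:misc}

\subsubsection*{Yomdin's lemma for curves}

\begin{lemma}[\cite{Y}]\label{yom}
Let $F_1,\dots,F_k:\bar B(0,2)\subset\R^N\to\R^N$ satisfy $\|D^jF_i\|\le K$ for $1\le j\le q$, where $K\ge1$. Let $\gamma$ be a segment in the unit ball, parametrized by arc length. Let $E$ be the set of parameters whose successive images all lie in the unit ball. Then
$$\int_E|(F_k\circ\dots\circ F_1\circ\gamma)'|\le2\,(CK^{1/q})^k,\qquad C=C(N,q).$$
\end{lemma}

\begin{proof}
Call a curve $c:[0,1]\to\bar B(0,2)$ {\sl short} if its derivatives of orders $1,\dots,q$ are bounded by $1$. If $c$ is short, then $|(F_i\circ c)^{(q)}|\le CK$. Cut $[0,1]$ into $CK^{1/q}$ equal parts and rescale each to $[0,1]$, so that the $q$--th derivative of $F_i\circ c$ becomes at most $1$. Each piece is then within $1$ of a polynomial curve $\pi$ of degree less than $q$.

The set $\{|\pi|\le2\}$ consists of at most $q$ intervals, and it contains all the parameters sent into the unit ball. On each of these intervals, rescaled to $[0,1]$, the curve is bounded by $3$ and its $q$--th derivative by $1$. So all the intermediate derivatives are bounded by $C$. Cutting into $C$ more parts, and discarding those which miss the unit ball, we obtain short curves. Start from the two halves of $\gamma$ and iterate. A short curve has length at most $1$.
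\end{proof}

\subsubsection*{Proof of Lemma~\ref{logt}}

Let $\chi$ be the top exponent of $F_0$. Choose $\chi_0>0$ such that $\cK_+=\cK\cap\{\chi>\chi_0\}$ has positive measure and $\cK\cap\{\chi=\chi_0\}$ is null. Put $\eta=\chi_0/10$ and $q=\lfloor c|\log\sigma|\rfloor$. We take $c$, independent of $A$, so small that for $2q$ steps from a point of $\cK$ the perturbed and unperturbed orbits, and the derivatives along them, differ by at most $\sqrt\sigma$.

Let $\mathcal G$ be the set of $z\in\cK$ for which the matrices $B=DF_0^q(z)$ and $B'=DF_0^q(F_0^qz)$ have norm at least $e^{\chi_0q}$, have second singular value at most $e^{\eta q}$, and satisfy
$$\|B'B\|\ge e^{-\eta q}\|B'\|\,\|B\| .$$
By Oseledets' theorem and the invariance of the volume, $\meas(\cK_+\setminus\mathcal G)\to0$ as $\sigma\to0$.

The image $z'$ of a point of $\mathcal G$ under $q$ consecutive maps $F_i$ lies within $\sqrt\sigma$ of $\cK$ and has $\|DF_0^q(z')\|\ge e^{\chi_0q}/2$. The points with these two properties which are not in $\mathcal G$ have measure $o(1)$: this is true separately outside $\cK$, in $\cK\setminus\cK_+$, and in $\cK_+$. The ratio $k/q$ is bounded in terms of $A$, and the $F_i$ are injective and preserve volume. Hence all the points of $\cK_+$, except a set of measure $o(1)$, are in $\mathcal G$ at each of the times $0,q,2q,\ldots\le k$.

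Along such an orbit let $B_i$ be the derivatives of the successive groups of $q$ maps. They satisfy the inequalities defining $\mathcal G$ up to factors $2$. So there are unit vectors $u_i,v_i$ with
$$B_i=\|B_i\|\big(u_iv_i^T+O(e^{-9\eta q})\big),\qquad|v_{i+1}\cdot u_i|\ge e^{-\eta q}/3 .$$
Suppose $|w\cdot v_i|\ge e^{-\eta q}|w|/4$. Then $|B_iw|\ge e^{9\eta q}|w|/8$, and $B_iw$ forms an angle $O(e^{-8\eta q})$ with $\pm u_i$. So $B_iw$ satisfies the same condition with respect to $v_{i+1}$. Starting from $w=v_1$, we obtain growth at rate at least $8\eta$. The last incomplete group costs at most a factor $e^{Cq}\le e^{\eta k}$ if $c$ is small. The lemma follows with $c_1=\frac12\min\{\chi_0,\meas\cK_+\}$. \qed

\end{document}
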